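\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Alexander polynomials of algebraic curves]{On the Alexander polynomials of irreducible algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The multiplicity of a root of the Alexander polynomial of an irreducible complex plane curve is bounded by an absolute constant, provided that the order of the root is not $6$, $10$, $14$ or $18$. Nothing is assumed about the degree or the singularities of the curve. It follows that the degree of the Alexander polynomial grows at most linearly with the degree of the curve, and that Kulikov's realization theorem for Hurwitz curves fails for algebraic curves.
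\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

In \cite{Ku2}, Kulikov determined which polynomials are Alexander polynomials of irreducible Hurwitz curves. This article concerns the same question for algebraic curves. We begin with the definitions.

Let $C\subset\P^2$ be an irreducible complex curve of degree $d$. Let $f(x,y)=0$ be its equation in the complement $\C^2$ of a generic line, and put $G=\pi_1(\C^2\setminus C)$. The {\it Alexander polynomial} $\Delta(t)$ of $C$ is the characteristic polynomial of the action of a meridian on $(G'/G'')\otimes\C$. A {\it cyclic multiple plane} $S_n$ is a smooth projective model of the surface $z^n=f(x,y)$. The following facts go back to Zariski and Libgober (see \cite{Li1}, \cite{GK}):
\begin{itemize}
\item[($i$)] $\Delta(t)\in\Z[t]$ and $\Delta(1)=1$;
\item[($ii$)] $\Delta(t)$ divides $(t^d-1)^{d-2}$;
\item[($iii$)] $b_1(S_n)$ is the number of roots of $\Delta(t)$, counted with multiplicities, which satisfy $t^n=1$.
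\end{itemize}
Thus every root of $\Delta(t)$ is a root of unity whose order divides $d$ and is not a prime power.

Hurwitz curves are topological analogues of algebraic curves, and they are isotopic to symplectic curves (see \cite{GK}). By Theorem 0.1 of \cite{Ku2}, every $P(t)\in\Z[t]$ whose roots are roots of unity and which satisfies $P(1)=1$ is the Alexander polynomial of an irreducible Hurwitz curve.

How large $\Delta(t)$ can be for an algebraic curve is one of the problems in \cite{Li2}. The curves of Albanese dimension one were treated in \cite{Ku1}; for Albanese dimension two see \cite{ACL}. Property ($ii$) gives the bound $\deg\Delta\leq(d-1)(d-2)$. For curves with nodes and cusps, Cogolludo-Agust\'\i n and Libgober \cite{CL} obtained a bound linear in $d$, which Kloosterman \cite{Kl} improved. All these bounds grow with $d$, so they exclude no polynomial. Awada and Golla \cite{AG} remark that they know of no polynomial which occurs for a symplectic curve and not for a complex one.

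Our results are as follows. The singularities of the curves are arbitrary.

\begin{thm}\label{main}
There is an absolute constant $B$ such that, for every irreducible algebraic curve $C\subset\P^2$, each root of $\Delta(t)$ of order different from $6,10,14,18$ has multiplicity at most $B$.
\end{thm}

\begin{thm}\label{linear}
Every irreducible algebraic curve of degree $d$ in $\P^2$ satisfies $\deg\Delta(t)\leq(B+18)d$.
\end{thm}

This order of growth is the best possible. For coprime $p$ and $q$, Oka's curves \cite{Ok} have degree $pq$ and $\deg\Delta=(p-1)(q-1)$ (see \cite{Li1}).

\begin{thm}\label{nonalg}
Let $P(t)$ be a product of cyclotomic polynomials with $P(1)=1$. Suppose that it has a root of multiplicity greater than $B$ and of order different from $6,10,14,18$; an example is $(t^4-t^2+1)^{B+1}$. Then $P(t)$ is the Alexander polynomial of an irreducible Hurwitz curve, but of no reduced algebraic curve of any degree.
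\end{thm}

The constant $B$ is effective, but we have not computed it. The proof requires a fraction in $(2/5,1/2)$ whose denominator is the order of the root, and for this reason it does not reach the four excluded orders. In particular, Theorem \ref{main} says nothing about curves with only nodes and cusps, since all their roots have order $6$. We expect that the exceptions can be removed.

\begin{conj}
Theorem \ref{main} holds for roots of all orders.
\end{conj}

In section 1, the multiplicity is identified with the dimension of a space of holomorphic $1$-forms. In section 2, we show that if this dimension is large, then the primitives of the forms satisfy a second order equation whose symbol has small degree. In section 3, this equation is identified with the Euler--Poisson--Darboux equation. In section 4, we show that along certain divisors the primitives have large orders of vanishing. In section 5, these orders are compared with the degree of a Wronskian, and the three theorems follow.

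Several classical ideas are used. Section 1 follows de Franchis's treatment of double planes \cite{dF}; see also \cite{Ku1}, \cite{CL}. Counting the zeros of a Wronskian is the method of \cite{BM}. The reduction in section 3 is in the spirit of Darboux's theory of Laplace equations \cite{Da}. Section 4 uses a case of the Schwarz--Kimura classification \cite{Ki}. The hypergeometric examples of \cite{CD} indicated that degree estimates alone would not be enough.

\section{Holomorphic $1$-forms on cyclic multiple planes}

From now on, $\Delta(t)$ has a root of order $N\notin\{6,10,14,18\}$ and of multiplicity $s\geq2$. Put $S=S_N$, choosing a model on which the covering group acts. Since $N$ divides $d$, the covering is branched only along $C$.

Let $a\in(0,1)$ be a fraction with denominator exactly $N$. Denote by $V_a$ the space of holomorphic $1$-forms on $S$ which are products of $f^a=z^{Na}$ and a rational form on $\P^2$. Property ($iii$), applied to the divisors of $N$, and the Hodge decomposition give
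$$s=\dim V_a+\dim V_{1-a}.$$
A form $\omega\in V_a$ is closed. A branch of its primitive $u$ is holomorphic near every point of $\P^2\setminus C$. Near a smooth affine point of $C$, the constant of integration can be chosen so that
\begin{equation}\label{shape}
u=f^ah,\qquad h\ \text{holomorphic}.
\end{equation}
Hence for $\omega\in V_a$ and $\omega'\in V_{a'}$ we have
\begin{equation}\label{wedge}
\omega\wedge\omega'=f^{a+a'-1}g\,dx\wedge dy,\qquad g\in\C[x,y],\quad\deg g\leq(1-a-a')d-3.
\end{equation}

\begin{lem}\label{pencil}
If $\omega,\omega'\in V_a\cup V_{1-a}$ are linearly independent, then $\omega\wedge\omega'\neq0$.
\end{lem}

\begin{proof}
Suppose that $\omega\wedge\omega'=0$. By the Castelnuovo--de Franchis theorem, both forms are pulled back by a map with connected fibres from $S$ onto a curve $\Gamma$. The covering group $\Z/N$ preserves this fibration. It acts faithfully on $\Gamma$, since it acts faithfully on $\C\omega$. The quotient of $\Gamma$ is dominated by $\P^2$, so it is $\P^1$. We obtain a pencil of plane curves with irreducible general member.

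Consider the members over the branch points of $\Gamma\to\P^1$. At most one of them contains $C$. The others are multiple, because $S\to\P^2$ is unramified along their components. A pencil of plane curves with irreducible general member has at most two multiple members (see \cite{CL}, section 2.2). So there are at most three branch points, and a faithful character of $\Z/N$ occurs at most once in $H^1(\Gamma,\C)$. But $\omega$, together with one of $\omega'$ and $\overline{\omega'}$, gives two independent classes with the same faithful character.
\end{proof}

Define $a$ by setting $1-2a$ equal to $1/N$, $2/N$ or $4/N$ according as $N$ is odd, $N\equiv0$ or $N\equiv2\pmod 4$. Its denominator is $N$. Since $N$ is neither a prime power nor one of $6,10,14,18$, we have
\begin{equation}\label{a}
0<1-2a<1/5 .
\end{equation}
By (\ref{wedge}), a form in $V_{1-a}$ has zero product with every form in $V_a\cup V_{1-a}$. As $s\geq2$, Lemma \ref{pencil} shows that $V_{1-a}=0$. Thus $V=V_a$ has dimension $s$.

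\section{Wronskians of the primitives}

In this section, we find a differential equation for the primitives of the forms in $V$. Given such primitives $u_1,u_2,\dots$, put $u_0=1$ and $v_i=f^{-a}u_i$.

\begin{lem}\label{wr}
Let $I_0,\dots,I_n$ be multi-indices of order at most $j$. Then
$f^{a+j}\det(\partial^{I_l}v_i)_{0\leq l,i\leq n}$ is a polynomial of degree at most $(j-na)d-\sum|I_l|$.
\end{lem}

\begin{proof}
A change of the constants of integration adds multiples of $v_0$ to $v_1,\dots,v_n$. Analytic continuation does the same, and it also multiplies $v_0$ and $f^a$ by mutually inverse constants. So our function is single-valued on $\C^2\setminus C$.

Near a smooth point of $C$, we may assume by (\ref{shape}) that $v_1,\dots,v_n$ are holomorphic. The functions $f^{a+j}\partial^{I_l}v_0$ are holomorphic there too. Hence our function is entire. Finally, near the points at infinity which are not on $C$, the derivative $\partial^Iv_i$ has growth of order at most $-ad-|I|$.
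\end{proof}

Take $u_1,\dots,u_s$ corresponding to a basis of $V$. Write the generic rank of the matrix $(\partial^Iv_i)_{|I|\leq j,\ 0\leq i\leq s}$ as $1+r_1+\dots+r_j$. Then $\sum r_j=s$, and $r_1=2$ by Lemma \ref{pencil}. Since $2-5a<0$, Lemma \ref{wr} gives $r_2\leq2$.

The symbols of the operators of order $j$ which annihilate all $v_i$ form a subspace of codimension $r_j$ in the binary forms of degree $j$. Multiplying a nonzero space of binary forms by all linear forms increases its dimension. Therefore $2=r_1\geq r_2\geq r_3\geq\cdots$. Let $k$ be the last index with $r_k=2$.

\begin{lem}\label{tail}
We have $s\leq2k+2$.
\end{lem}

\begin{proof}
We may assume that $r_{k+1}=r_{k+2}=1$. Let $E_j$ be the span of the vectors $\partial^I(u_0,\dots,u_s)$ with $|I|\leq j$. Both $E_{k+1}/E_k$ and $E_{k+2}/E_{k+1}$ have rank one. So near a general point there is a nonzero vector field $\xi$ with $\xi E_{k+1}\subset E_{k+1}$.

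For general $p\in S$, the annihilator of $E_{k+1}(p)$ is identified with the space $V(p)$ of the forms $du\in V$ such that $u-u(p)$ vanishes at $p$ to order at least $k+2$. Its dimension is $s-2k-1>0$. The rational map $p\mapsto V(p)$ is constant along $\xi$. It is not constant on $S$, because the forms in $V(p)$ vanish at $p$. So its Stein factorization is a fibration of a blow-up of $S$ over a curve.

The forms in $V(p)$ vanish on the general fibre passing through $p$, and hence come from the base of the fibration. By Lemma \ref{pencil}, $\dim V(p)\leq1$.
\end{proof}

It remains to bound $k$. Up to the end of the proof, {\it we assume that $k$ exceeds a sufficiently large absolute constant.} All constants in the symbols $O(\cdot)$ are absolute. Put
$$\delta=d/k .$$
Replacing $V$ by a general subspace, we may assume that $\dim V=2k$ and $r_1=\dots=r_k=2$.

Since $r_2=2$, the functions $v_i$ are annihilated by a second order operator $\mathcal P$. Its coefficients can be taken to be the polynomials of Lemma \ref{wr} with $j=2$ and $n=4$. Their degrees are at most $(2-4a)d<d$. The symbol of $\mathcal P$ is nonzero, because $r_1=2$. Dividing it by the greatest common divisor of its coefficients, we get a quadratic form
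$$Q(\xi,\eta)=Q_0\xi^2+Q_1\xi\eta+Q_2\eta^2,\qquad Q_i\in\C[x,y].$$
After a general linear change of coordinates, $Q_0$ and $Q_2$ are nonzero and coprime, and $\deg Q_2=\max\deg Q_i$.

Let $W$ be the polynomial of Lemma \ref{wr}, with $j=k$ and $n=2k$, which corresponds to the derivatives
$$\partial_x^i\quad(0\leq i\leq k),\qquad\partial_x^i\partial_y\quad(0\leq i\leq k-1).$$
The equation $\mathcal Pv=0$ expresses all derivatives of order at most $k$ through these. Hence $W\neq0$, and
\begin{equation}\label{degW}
\deg W\leq k(1-2a)d-k(k+1)<kd/5 .
\end{equation}
In particular, $\delta\geq1$.

\begin{lem}\label{symbol}
We have $\deg Q_i\leq\delta$, and $f$ divides $Q(f_x,f_y)$. The discriminant of $Q$ is not a square in $\C(x,y)$.
\end{lem}

\begin{proof}
Let $W'$ be defined as $W$, but with $x$ and $y$ interchanged. In the space of forms of degree $j$ modulo $Q$, the change from the basis $\xi^j,\xi^{j-1}\eta$ to the basis $\eta^j,\eta^{j-1}\xi$ has determinant $\pm(Q_0/Q_2)^{j-1}$. Hence
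$$W'=\pm(Q_0/Q_2)^{k(k-1)/2}\,W.$$
So $Q_2^{k(k-1)/2}$ divides $W$, and (\ref{degW}) gives $\deg Q_2\leq\delta$.

The leading pole in the identity $\mathcal P(f^{-a})=0$ shows that the symbol of $\mathcal P$, evaluated on $df$, vanishes on $C$. The factor removed from the symbol has degree less than $d$, and $f$ is irreducible. Therefore $f$ divides $Q(f_x,f_y)$.

If the discriminant is a square, then $Q$ is a product of two linear forms with polynomial coefficients of degree at most $\delta$. One of them is a vector field $\xi$ tangent to $C$. By (\ref{shape}), $f^{-a}\xi u$ is a polynomial for every primitive $u$. Its degree is at most $\delta-ad<0$. So all forms in $V$ vanish on $\xi$, contrary to Lemma \ref{pencil}.
\end{proof}

\section{Reduction to the Euler--Poisson--Darboux equation}

Let $\pi:\Sigma\to\P^2$ be the normal double plane defined by the square root of the discriminant of $Q$. The {\it degree} of a divisor on $\Sigma$ is its intersection number with the preimage of a general line. We call a prime divisor of $\Sigma$ {\it special} if it lies over the zero set of the discriminant or over the line at infinity. By Lemma \ref{symbol}, the special divisors have total degree $O(\delta)$.

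The characteristic curves of $Q$ form two foliations on $\Sigma$, interchanged by the covering involution. Near a general point of a non-special divisor, they have first integrals $x_1,x_2$ which are local coordinates. By Lemma \ref{symbol}, $C$ is a characteristic curve and is not contained in the discriminant curve. Therefore $\pi^{-1}(C)=C_1\cup C_2$, where $C_i$ has degree $d$ and is locally given by $x_i=0$.

The equation $\mathcal P(f^{-a}u)=0$ has the solution $u=1$. So it can be written as
\begin{equation}\label{laplace}
\partial_1\partial_2u=A_1\partial_1u+A_2\partial_2u,\qquad\partial_i=\partial/\partial x_i .
\end{equation}
Put $\alpha=A_1dx_2$ and $\beta=A_2dx_1$. These forms depend neither on the first integrals nor on the affine chart, and the involution interchanges them.

\begin{lem}\label{poles}
The forms $\alpha$ and $\beta$ are rational. If $p_Z\geq0$ is the larger of their pole orders along a prime divisor $Z$, then
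$$\sum_{Z\neq C_1,C_2}p_Z\deg Z\leq2d/5+O(\delta).$$
Along $C_1$ we have $A_1=O(x_1)$ and $A_2=a/x_1+(\text{holomorphic})$.
\end{lem}

\begin{proof}
Let $\lambda_1,\lambda_2$ be the roots of $Q(1,\lambda)$, numbered so that $\eta_i=dx+\lambda_idy$ is proportional to $dx_i$. Write $\omega\in V$ as $\omega_1+\omega_2$, where $\omega_i=\varphi_i\eta_i$. Equation (\ref{laplace}) says that $d\omega_1=\alpha\wedge\omega_1-\beta\wedge\omega_2$. For two independent forms $\omega,\omega'\in V$, Cramer's rule gives
$$\alpha=\frac{\varphi_2\,d\omega_1'-\varphi_2'\,d\omega_1}{\omega\wedge\omega'}\,\eta_2,$$
and a similar formula for $\beta$. So $\alpha$ and $\beta$ are rational.

Away from $C$, the forms $\omega$ and $\omega'$ are holomorphic, and poles arise in two ways. The first source is the zero divisor of $\omega\wedge\omega'$. By (\ref{wedge}) and (\ref{a}), it has degree less than $d/5$ on $\P^2$, hence less than $2d/5$ on $\Sigma$. The second source is a fixed list of rational expressions in $x,y,\lambda_1,\lambda_2$ and the first derivatives of $\lambda_1,\lambda_2$. By Lemma \ref{symbol}, their poles have total degree $O(\delta)$.

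Near a general point of $C_1$, write $u=x_1^ah$ and $A_2=(a+A_2')/x_1$. Then (\ref{laplace}) becomes
$$x_1\partial_1\partial_2h=A_1(ah+x_1\partial_1h)+A_2'\partial_2h .$$
The two such equations given by $\omega$ and $\omega'$ have a determinant which does not vanish on $C_1$. Indeed, the nonzero polynomial $g$ in (\ref{wedge}) has degree less than $d$, so it is not divisible by $f$. Hence $A_1$ and $A_2'$ vanish on $C_1$.
\end{proof}

\begin{prop}\label{epd}
We have $a\,d\alpha=\beta\wedge\alpha=-a\,d\beta$.
\end{prop}

\begin{proof}
Consider the rational $2$-form
$$\Psi=\beta\wedge\alpha-a\,d\alpha=(A_1A_2-a\,\partial_1A_1)\,dx_1\wedge dx_2 .$$
By Lemma \ref{poles}, it vanishes along $C_1$. By the symmetric statement, it is regular along $C_2$. Along any other $Z$, its pole has order at most $2p_Z$.

The divisor of a nonzero rational $2$-form on $\Sigma$ has degree $O(\delta)$, as one sees from $\pi^*(dx\wedge dy)$. So $\Psi\neq0$ would imply $d\leq4d/5+O(\delta)$, which is false for large $k$. The second equality follows from the first by the involution.
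\end{proof}

By Proposition \ref{epd}, the form $\gamma=-(\alpha+\beta)/a$ is closed. Write it locally as $dT/T$. The same proposition shows that $T\alpha$ and $T\beta$ are closed. So there are local functions $X,Y$ such that
$$dX=-T\beta/a,\qquad dY=T\alpha/a,\qquad X-Y=T .$$
They are first integrals of the two foliations, and they are nonconstant because $\alpha$ and $\beta$ have poles. In these coordinates, (\ref{laplace}) is the Euler--Poisson--Darboux equation
$$(X-Y)\,u_{XY}=a\,(u_X-u_Y).$$
The vector fields $D_X=T\partial_X$ and $D_Y=T\partial_Y$ are dual to $-\beta/a$ and $\alpha/a$, so they are rational on $\Sigma$. In terms of them, the equation is
\begin{equation}\label{EPD}
D_XD_Yu-D_Yu=a(D_Xu-D_Yu).
\end{equation}

Let $m_Z\in\C$ be the residue of $\gamma$ along $Z$. By Lemma \ref{poles}, $m_{C_1}=m_{C_2}=-1$. The residue theorem on the preimage of a general line gives $\sum_{Z\neq C_i}m_Z\deg Z=2d$. We call $Z\neq C_1,C_2$ {\it critical} if $\re m_Z>p_Z$. By Lemma \ref{poles},
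\begin{equation}\label{total}
\sum_{Z\ \rm critical}(\re m_Z-p_Z)\deg Z\geq8d/5-O(\delta)\geq d .
\end{equation}
Since the line at infinity is general, no critical divisor lies over it.

\section{Orders of vanishing along critical divisors}

For a critical divisor $Z$, let $\ell_Z$ be the sum of $|\ord_Z\alpha|$, $|\ord_Z\beta|$ and the pole orders of $D_X$ and $D_Y$ along $Z$. This section contains the proof of the following statement.

\begin{prop}\label{local}
Every critical divisor $Z$ is special. Near its general point, the space spanned by $1$ and the primitives of the forms in $V$ has a basis $\tilde u_0,\dots,\tilde u_{2k}$ such that
$$\ord_Z\tilde u_l\geq(l/8-1)(\re m_Z-p_Z)-\ell_Z .$$
\end{prop}

Write $m=m_Z$ and $p=p_Z$; note that $p\geq1$. Take local coordinates $(z,w)$ centred at a general point of $Z=\{z=0\}$. We work with formal series, in the ring $\mathcal O=\C[[z,w]][z^{-1}]$. A {\it unit} means an invertible element of $\C[[z,w]]$.

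\subsection{Formal coordinates}
Since $\gamma$ is closed, we have $\gamma=m\,dz/z+d(z^{-q}\varepsilon)$. Here either $q=0$ and $\varepsilon$ is holomorphic, or $q>0$ and $\varepsilon$ is a unit.

We first construct the series $b=Y/T$, that is, a solution $b\in\mathcal O$ of
\begin{equation}\label{b}
db+b\gamma=\alpha/a .
\end{equation}
Let $\gamma_z$ be the $dz$-component of $\gamma$. If $q>0$, the operator $\partial_z+\gamma_z$ is bijective on $\mathcal O$. If $q=0$, it maps $z^n\C[[z,w]]$ bijectively onto $z^{n-1}\C[[z,w]]$ for all $n\geq-p$, because $\re m>p$. So the $dz$-component of (\ref{b}) has a solution $b$, with $\ord b\geq1-p$ when $q=0$. By Proposition \ref{epd}, the error in the $dw$-component is annihilated by $\partial_z+\gamma_z$. It is therefore zero.

We also have $d(b+1)+(b+1)\gamma=-\beta/a$. Comparing leading terms at our general point, we see that each of $b$ and $b+1$ is a power of $z$ times a unit. Put
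$$c=\frac XY=\frac{b+1}{b},\qquad d\log Y=\gamma+\frac{db}b,\qquad d\log X=d\log Y+\frac{dc}c .$$
Interchanging the two foliations if necessary, we may assume that $\ord c\geq0$.

Let $\mu=m+\ord b$ be the residue of $d\log Y$. If $q=0$, then
\begin{equation}\label{mu}
\re\mu>\re m-p>0 .
\end{equation}
For any $q$, the leading terms of $\alpha=ab\,d\log Y$ and $\beta=-a(b+1)\,d\log X$ are multiples of $dz$. So both foliations are tangent to $Z$, and $Z$ is special.

By the implicit function theorem, there is a series $\tau$, equal to $z$ times a unit, such that $d\log Y=d\tau/(\tau\phi(\tau))$, where
$$\phi=1/\mu\quad\text{if }q=0,\qquad\phi=\tau^q/(\mu\tau^q-q)\quad\text{if }q>0 .$$
Put $\phi_0=\phi(0)$. In the variables $(\tau,c)$, let $H=\phi(\tau)\tau\partial_\tau$. Then
$$D_X=(c-1)\partial_c,\qquad D_Y=(c-1)(H-c\,\partial_c),$$
and (\ref{EPD}) becomes
\begin{equation}\label{hyp}
c(1-c)\,\partial_c^2u+\big((1-a-H)-c\,(1+a-H)\big)\partial_cu+aHu=0 .
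\end{equation}
If $H$ is replaced by a number $\theta$, this is the hypergeometric equation with parameters $(a,-\theta;1-a-\theta)$. We denote it by $\mathcal H_\theta$. Its exponent differences at $0,1,\infty$ are $\theta+a$, $1-2a$, $\theta+a$.

\subsection{Expansions of the primitives}
Let $c_0$ be the value of $c$ at the origin. If $c_0\neq0,1$, put $e=0$ and $\kappa=c$. If $c_0=0$ or $c_0=1$, put $\sigma=c$ or $\sigma=1-c$ respectively, and write $\sigma=\tau^e\kappa$ with $e\geq1$ and $\kappa$ a unit. Let $\kappa_0$ be the value of $\kappa$ at the origin, and let $L$ be the pole order of $D_X$.

When $q=0$, we have $\ord\alpha=\ord b-1$ and $\ord\beta=\ord(b+1)-1$. Since $c-1=1/b$, this gives
\begin{equation}\label{Le}
L+e\leq\ell_Z .
\end{equation}

If $e>0$, put $E=\sigma\partial_\sigma$. Equation (\ref{hyp}) is then equivalent to
\begin{equation}\label{euler}
E(E-\Lambda)u=\sigma(E+a)(E-H)u,
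\end{equation}
where $\Lambda=H+a$ if $c_0=0$, and $\Lambda=1-2a$ if $c_0=1$. In the variables $(\tau,\kappa)$, we have $E=\kappa\partial_\kappa$ and $H=\phi(\tau)(\tau\partial_\tau-eE)$.

\begin{lem}\label{expand}
Every solution $u\in\C[[z,w]]$ of (\ref{EPD}) can be written as
$$u=\sum_{j\geq-L}\tau^jh_j(\kappa),\qquad h_j\in\C[[\kappa-\kappa_0]].$$
\end{lem}

\begin{proof}
On the curve $w=0$, the function $\kappa$ is a power series $\kappa^*(\tau)$. Put $\eta=\kappa-\kappa^*(\tau)$. The form $d\tau\wedge d\kappa$ differs from $\beta\wedge\alpha$ by a power of $z$ and a unit. Since our point is general, its coefficient does not vanish identically on $w=0$. Hence $\C((z))[[w]]=\C((\tau))[[\eta]]$, and we can expand $u$ in powers of $\eta$.

The constant term lies in $\C[[\tau]]$. The coefficient of $\eta$ lies in $\tau^{-L}\C[[\tau]]$, because $\partial_\kappa=\pm\tau^e(c-1)^{-1}D_X$.

Equation (\ref{hyp}) for $e=0$, and equation (\ref{euler}) for $e>0$, is a polynomial in $\tau\partial_\tau$ and $\partial_\eta$ of order two, with coefficients in $\C[[\tau,\eta]]$. At the origin, the coefficient of $\partial_\eta^2$ is $c_0(1-c_0)$, $\kappa_0^2(1+e\phi_0)$ or $\kappa_0^2$. It is nonzero in each case. Solving recursively in powers of $\eta$, we get $u\in\tau^{-L}\C[[\tau,\eta]]$.
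\end{proof}

We now regroup this series by powers of $\tau$ with $c$ held fixed. If $e=0$, give the term $\tau^jh_j$ the {\it weight} $j$.

Let $e>0$. By (\ref{euler}), $I_j(E)h_j$ is obtained from the preceding $h_i$ by applying $E$ and multiplying by $\kappa$. Here
$$I_j(\lambda)=\lambda\big(\lambda-a-\phi_0(j-e\lambda)\big)\ \ \text{if }c_0=0,\qquad I_j(\lambda)=\lambda(\lambda-1+2a)\ \ \text{if }c_0=1 .$$
By induction, each $h_j$ is a finite combination of the functions $\kappa^\lambda\log^n\kappa$. Give the term $\tau^j\kappa^\lambda\log^n\kappa$ the {\it weight} $\nu=j-e\lambda$; thus $\tau^j\kappa^\lambda=\tau^\nu\sigma^\lambda$.

Every pair $(j,\lambda)$ occurring in $u$ comes from an occurring pair with $I_j(\lambda)=0$, by multiplications by $\sigma$ and, only if $q>0$, by $\tau$. The pairs with $I_j(\lambda)=0$ have weights
\begin{equation}\label{weights}
j,\qquad j-e(1-2a),\qquad\text{or}\qquad(j-ea)/(1+e\phi_0),
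\end{equation}
and in these cases $\lambda=0$, $\lambda=1-2a$ or $\lambda=a+\phi_0\nu$ respectively. The number $1/(1+e\phi_0)$ has positive real part and modulus at most $1$. So all weights in $u$ satisfy
\begin{equation}\label{lower}
\re\nu\geq-L-e,
\end{equation}
and only finitely many of them have real part below a given bound.

The series with this finiteness property form an integral domain. Order the weights by their real parts and then by their imaginary parts. The {\it weight} of a series is the least weight occurring in it, and its {\it initial form} is the sum of the terms of that weight. Weights add and initial forms multiply, so both extend to the field of fractions. The derivation $\partial_c$ does not lower weights, and $H$ raises them by at least $q$. We shall use three facts.

\smallskip
(A) {\it The initial forms of the solutions of a given weight $\nu$ span a space of dimension at most two. If $\theta=\phi_0\nu$ satisfies $\theta+a\notin\Z$, each of them is $\tau^\nu F(c)$ with $F$ a solution of $\mathcal H_\theta$.}

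Indeed, an initial form satisfies the equation with $\phi$ replaced by $\phi_0$. This proves (A) for $e=0$. For $e>0$, the recursion in weight $\nu$ has the indicial roots $0$ and $\theta+a$, or $0$ and $1-2a$. It leaves at most two free constants, and it produces no logarithms unless the roots differ by an integer.

\smallskip
(B) {\it If $q=0$ and a solution $u\in\C[[z,w]]$ has weight $\nu$, then $\ord_Zu\geq\re\nu$.}

We may assume that $\re\nu\geq0$ and $e>0$. Consider a weight $\nu'$ of the third kind in (\ref{weights}). Both $\nu'$ and $\phi_0\nu'=(j-ea)/(\mu+e)$ have real parts of the sign of $j-ea$. Hence all terms of $u$ have $\re\lambda\geq0$, and so $j\geq\re\nu$.

\smallskip
(C) {\it Let $u$ be a primitive of a form in $V$, and let $K$ be the field generated by all derivatives of $u$ of positive order with respect to $D_X$ and $D_Y$. Then the initial forms of any three nonzero elements of $K$ are algebraically dependent over $\C$.}

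Indeed, $K\subset\C(\Sigma)(f^a)$. So the three elements satisfy a polynomial relation, and we take its part of least weight.

\subsection{The possible weights}

\begin{lem}\label{regular}
We have $q=0$.
\end{lem}

\begin{proof}
Suppose that $q>0$. Then all weights are rational, with bounded denominators. By (A), some primitive $u$ has weight $\nu\notin\{0,-q\}$. Its initial form is $\tau^\nu F$ with $F$ a solution of $\mathcal H_0$, so $F'$ is a constant multiple of $c^{a-1}(1-c)^{-2a}$. The initial form of $Hu$ is $-(\nu/q)\tau^{\nu+q}F$. Rewrite (\ref{hyp}) as
\begin{equation}\label{cons}
\partial_c\big(c^{1-a}(1-c)^{2a}\partial_cu\big)=c^{-a}(1-c)^{2a-1}\big((1-c)H\partial_cu-aHu\big).
\end{equation}

Neither $c^{a-1}(1-c)^{-2a}$ nor $c^{-a}(1-c)^{2a-1}$ has an algebraic primitive. Indeed, by taking a trace we could assume that the primitive is $c^a(1-c)^{1-2a}R$, respectively $c^{1-a}(1-c)^{2a}R$, with $R$ rational. Local expansions show that $R$ has no finite poles and vanishes at infinity, which is impossible.

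{\it We claim that $c$ belongs to the completion $\widehat K$ of $K$ with respect to the weight.} For any $\rho$ with $\partial_c\rho\neq0$,
\begin{equation}\label{iter}
-D_Y\rho/D_X\rho=c-H\rho/\partial_c\rho .
\end{equation}
We first choose $\rho$ so that $H\rho/\partial_c\rho$ has positive weight. If $\partial_cu$ has weight less than $\nu+q$, take $\rho=u$. Otherwise $F$ is constant, and (\ref{cons}) shows that $\partial_cu$ has weight exactly $\nu+q$. In this case take $\rho=D_Xu$. Its initial form is not annihilated by $\partial_c$, for otherwise (\ref{cons}) would give an algebraic primitive of $c^{-a}(1-c)^{2a-1}$. So this $\rho$ has the required property.

Thus (\ref{iter}) is an element of $K$ which differs from $c$ by an element of positive weight. Taking it as the new $\rho$ raises the weight of the difference by at least $q$. Iteration proves the claim.

Consequently $\widehat K$ is stable under $\partial_c$ and $H$, and it contains $\partial_cu$ and $Hu$. The element $Hu$ has nonzero weight. So, by (C), the residue field is algebraic over $\C(c)$. Hence $\widehat K=\mathbb F((\zeta))$, where $\mathbb F$ is an algebraic extension of $\C(c)$. We may enlarge $\mathbb F$ by finite extensions.

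The form $d\log Y$ takes the values $0$ and $1$ on the commuting derivations $\partial_c$ and $H$. So it is a closed form over $\widehat K$. Integrating its polar part, we write it as $d\psi$, with $\psi\in\widehat K$, plus a form with at most a logarithmic pole. Then $\partial_c\psi$ has nonnegative weight. Also $H\psi$ has weight zero, so $\psi$ has weight at most $-q$. Choose $\zeta$ so that $\psi$ is a negative power of it. Then $\partial_c\zeta/\zeta$ has weight at least $q$.

Let $F_0\in\mathbb F$ be the leading coefficient of $Hu$ as a series in $\zeta$. Computing $\partial_c(Hu)/Hu$ modulo positive weights in two ways, we get $F_0'/F_0=F'/F$. So $F$ is algebraic, and therefore $F$ and $F_0$ are constant. In particular, $\partial_cu$ has weight greater than $\nu$.

Now compare the coefficients of the power of $\zeta$ of weight $\nu+q$ in (\ref{cons}). On the left we get the derivative of an element of $\mathbb F$, since the terms containing $\partial_c\zeta$ have greater weight. On the right we get a nonzero constant multiple of $c^{-a}(1-c)^{2a-1}$. This is a contradiction.
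\end{proof}

\begin{lem}\label{schwarz}
If a primitive $u$ has weight $\nu$, then $\theta=\nu/\mu$ belongs to the set
$$\Theta=\{0,\ -a,\ -2a,\ \tfrac12-a\}+\Z .$$
\end{lem}

\begin{proof}
We may assume that $\theta\neq0$ and $\theta+a\notin\Z$. By (A), the initial form of $u$ is $\tau^\nu F$, where $F$ is a solution of $\mathcal H_\theta$. It is nonconstant, since $\theta\neq0$.

Suppose that $F'/F$ is transcendental over $\C(c)$. Put $\rho=D_Yu/D_Xu$. The elements $D_Xu$, $\rho$ and $D_Y\rho/D_X\rho$ of $K$ have the initial forms
$$\tau^\nu(c-1)F',\qquad\theta F'/F-c,\qquad-c .$$
These are algebraically independent, contrary to (C).

So $F'/F$ is algebraic, and the line $\C F$ has a finite orbit under the monodromy group of $\mathcal H_\theta$. If this group is reducible, then one of the numbers $a$, $-\theta$, $1-2a-\theta$, $1-a$ is an integer. Hence $\theta\in\Z$ or $\theta+2a\in\Z$.

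If the group is irreducible, then its image in $PGL_2(\C)$ is dihedral (possibly infinite), tetrahedral, octahedral or icosahedral. By (\ref{a}), the local monodromy at $c=1$ has order at least $6$ in $PGL_2(\C)$. So the image is dihedral, and this local monodromy is a rotation. The local monodromies at $0$ and $\infty$ are then involutions, which means that $\theta+a\in\frac12+\Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We have already seen that $Z$ is special. By (A) and Lemma \ref{schwarz}, there is a basis $\tilde u_0,\dots,\tilde u_{2k}$ with weights $\theta_l\mu$, where $\theta_0\leq\theta_1\leq\cdots$ belong to $\Theta$ and no value occurs more than twice. As $\Theta$ consists of at most four classes modulo $\Z$, we have $\theta_l\geq\theta_0+l/8-1$. By (B), (\ref{lower}) and (\ref{Le}),
$$\ord_Z\tilde u_l\geq\theta_l\re\mu\geq(l/8-1)\re\mu-\ell_Z .$$
For $l\geq8$, the required inequality follows from (\ref{mu}). For $l<8$, it holds because $\tilde u_l$ is holomorphic.
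\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $k$ is large. By Proposition \ref{local}, the critical divisors have total degree $O(\delta)$.

By Lemma \ref{poles}, the coefficients of $\alpha$ and $\beta$ with respect to $dx,dy$ have poles of total degree $O(d)$. The same bound then holds for the zeros of those which are not identically zero. The components of $D_X$ and $D_Y$ are fixed rational expressions in these coefficients. Passing from $x,y$ to local coordinates on $\Sigma$ changes the orders of forms and vector fields along a critical divisor by at most one. Therefore
$$\sum_{Z\ \rm critical}\ell_Z\deg Z=O(d).$$

Near a general point of a critical divisor $Z$, compute $W$, up to a constant factor, in the basis of Proposition \ref{local}. Each of $\partial_x$ and $\partial_y$ lowers the order along $Z$ by at most two. Each term of the determinant contains $k(k+1)$ differentiations. Hence, for $k\geq40$,
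\begin{align*}
\ord_Z\pi^*W&\geq\sum_{l=0}^{2k}\ord_Z\tilde u_l-2k(k+1)\\
&\geq\frac{k^2}5(\re m_Z-p_Z)-(2k+1)\ell_Z-2k(k+1).
\end{align*}
Multiply by $\deg Z$ and sum over the critical divisors. By (\ref{degW}) and (\ref{total}),
$$\frac{2kd}5\geq\frac{k^2d}5-O(kd)-O(k^2\delta)=\frac{k^2d}5-O(kd).$$
So $k$ is bounded by an absolute constant. By Lemma \ref{tail}, so is $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
By property ($ii$), $\Delta(t)$ has at most $d$ distinct roots, each of multiplicity less than $d$. There are $2+4+6+6=18$ roots of unity of orders $6,10,14,18$. By Theorem \ref{main}, every other root has multiplicity at most $B$. Hence $\deg\Delta\leq Bd+18d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonalg}]
By Theorem 0.1 of \cite{Ku2}, $P(t)$ is the Alexander polynomial of an irreducible Hurwitz curve. The Alexander polynomial of a reducible curve vanishes at $t=1$ (see \cite{GK}), so an algebraic curve with Alexander polynomial $P(t)$ would be irreducible. Theorem \ref{main} excludes such a curve.
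\end{proof}

\end{document}
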